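\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\span}{\operatorname{span}}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[Vanishing Sums of Products of Linear Forms]{Near-Linear Rank Bounds for Vanishing Sums of Products of Linear Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the rank of identities $T_1+\cdots+T_k=0$ in which each $T_i$ is a product of linear forms over a field of characteristic zero. If the terms have no common factor and no proper subsum vanishes, then their linear factors span a space of dimension at most $80k(1+\log k)$, whatever the degree. This improves the quadratic bound of Saxena and Seshadhri, and proves the linear rank conjecture of Dvir and Shpilka up to a logarithmic factor. As a consequence, we obtain a criterion for the uniqueness of product decompositions. We also settle the one-splitting and two-splitting conjectures of Ilten and S\"u\ss\ in characteristic zero. The rank bound rests on a no rank-jump lemma for logarithmic one-forms, analogous to a lemma of Huang and Tsai for linear maps between matrix spaces.
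\end{abstract}

\maketitle

\section{Introduction}

Identities among products of linear forms arise in the study of depth-three arithmetic circuits, hyperplane arrangements, and the product rank (or Chow rank) of polynomials; see \cite{DS,PY,IT,IS}. They have the form
\begin{equation}\label{eq:identity}
T_1+\cdots+T_k=0,\qquad T_i=c_i\ell_{i1}\cdots\ell_{id},
\end{equation}
where the $c_i$ are nonzero scalars and the $\ell_{ij}$ are nonzero linear forms. The \emph{rank} of \eqref{eq:identity} is the dimension of the span of the $\ell_{ij}$. The identity is \emph{simple} if its terms have no common factor, and \emph{minimal} if no nonempty proper subsum vanishes. All identities are built from simple minimal ones by inserting common factors and adding. The basic question is how large the rank of a simple minimal identity can be.

Dvir and Shpilka \cite{DS} proved the bound $2^{O(k^2)}(\log d)^{k-2}$ and conjectured that the rank is $O(k)$. Kayal and Saxena \cite{KSx} showed that the conjecture fails in positive characteristic. Over the real field, Kayal and Saraf \cite{KSf} removed the dependence on $d$ and obtained $2^{O(k\log k)}$. Saxena and Seshadhri \cite{SS} reduced this to $3k^2$, and their theorem gives $O(k^2)$ over $\C$ when combined with the Sylvester--Gallai bounds of Dvir, Saraf, and Wigderson \cite{DSW}. To our knowledge, no subquadratic bound has been proved for general identities. A linear bound for identities among product tensors follows from the work of Lovitz and Petrov \cite{LP}.

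Ilten and S\"u\ss\ \cite{IS} studied identities that need not be simple or minimal, viewed as linear subspaces of the hypersurface $\sum_i\prod_jx_{ij}=0$. Their one-splitting and two-splitting conjectures predict the exact dimensions at which such a subspace must annihilate one term, or a sum of two terms. They proved both conjectures when $k\le6$ or $d=4$.

Throughout, $\F$ is a field of characteristic zero. The coefficients of finitely many polynomials generate a subfield that embeds in $\C$, so in the proofs we take $\F=\C$. Write $h_n=1+\frac12+\cdots+\frac1n$, with $h_0=0$. For a real function $w$ on a finite set, $w(S)$ denotes the sum of its values on $S$.

The principal result, Theorem~\ref{thm:main}, bounds the rank of a simple minimal identity by $80(k-1)h_{k-2}$. It falls short of the conjecture of Dvir and Shpilka by a factor of order $\log k$, and Example~\ref{ex:linear} shows that no more than this factor can be saved. The bound is a special case of Theorem~\ref{thm:general}, which applies to nonlinear relations as well. Corollary~\ref{cor:unique} deduces a uniqueness criterion for product decompositions. Theorem~\ref{thm:split} proves both conjectures of Ilten and S\"u\ss\ for all $k$ and $d$ in characteristic zero.

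The main lemma of the proof resembles the no rank-jump lemma of Huang and Tsai \cite[Lemma~2.2]{HT}. By differentiating minors and comparing degrees, they show that the rank of a linear matrix map on the determinantal hypersurface controls its rank everywhere, and they apply this inductively. We show likewise that the ranks of logarithmic one-forms on one suitably chosen polar hyperplane control their ranks on the whole space, up to an additive constant. For a single form, their argument applies to the Hessian (Lemma~\ref{lem:one}). For a space of forms, we use a comparison of traces (Lemma~\ref{lem:jump}). This step uses the isotropic positions of Lewis, Barthe, and Forster \cite{Le,Ba,Fo}, together with estimates for collinear points of the kind found in \cite{Pa,DSW}. Restriction to a hyperplane has been used for rank bounds since \cite{DS}, and Hessian methods were applied to pencils of products by Pereira and Yuzvinsky \cite{PY}.

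Two problems remain open. One is to remove the factor $\log k$. The other is to find a bound that is nearly linear in $k$ in positive characteristic, where a dependence on $d$ is unavoidable.

Section~2 translates identities into relations among logarithmic forms. Section~3 collects the facts on weights that we need. Section~4 states the rank bounds and their applications, gives examples, and ends with the auxiliary lemmas and proofs.

\section{Relations among logarithmic forms}

A \emph{system} on a complex affine space $X$ consists of a finite-dimensional complex vector space $\Lambda$, finitely many distinct hyperplanes $H_f=\{\ell_f=0\}$ indexed by $f\in\A$, and nonzero functionals $m_f\in\Lambda^*$. Let $u_f=d\ell_f$ be the linear part of the affine function $\ell_f$. For $\lambda\in\Lambda$ and a subspace $\Lambda'\subseteq\Lambda$, put
\[
\omega_\lambda=\sum_{f\in\A}m_f(\lambda)\frac{u_f}{\ell_f},\qquad
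V(\Lambda')=\span\{u_f: m_f|_{\Lambda'}\ne0\},\qquad
v(\Lambda')=\dim V(\Lambda').
\]
We call $v$ the \emph{rank function} and write $V=V(\Lambda)$. A subspace $\Lambda'$ is itself regarded as a system, by restricting the $m_f$ and discarding those that become zero. We use the same convention of discarding zero functionals below.

Let $K=\C(X)$, and extend $\lambda\mapsto\omega_\lambda$ linearly over $K$. A \emph{relation} is an element $\tau\in\Lambda\otimes K$ with $\omega_\tau=0$. The system is \emph{dependent} if it has a nonzero relation, that is, if $\omega_{\lambda_1}\wedge\cdots\wedge\omega_{\lambda_r}=0$ for a basis $\lambda_1,\ldots,\lambda_r$ of $\Lambda$. It is \emph{fully dependent} if $\Lambda\neq0$ and there is no proper subspace $\Lambda'$ for which $\Lambda'\otimes K$ contains every relation. A \emph{circuit} is a dependent system with no dependent proper subspace. Every circuit is fully dependent, and every dependent system contains a circuit.

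If $H_f$ and $H_g$ are not parallel, the set of indices of all hyperplanes containing $H_f\cap H_g$ is called a \emph{pencil}. The linear parts in a pencil are pairwise nonproportional and span a plane. Two indices lie in at most one pencil.

For $e\in\A$, the \emph{restriction} to $H_e$ is the system on $H_e$ with the same space $\Lambda$ and with one hyperplane for each pencil $L\ni e$, carrying the functional $\sum_{f\in L\setminus\{e\}}m_f$. Its form attached to $\lambda$ is the pullback of $\omega_\lambda-m_e(\lambda)u_e/\ell_e$. Its rank function is denoted by $v_e$. Since the functionals in a pencil can cancel, $v_e$ may be much smaller than $v$.

\begin{lemma}\label{lem:inherit}
Let a system with space $\Lambda$ be given.
\begin{enumerate}
\item If it is dependent and $e\in\A$, then $\ker m_e$ is dependent in the restriction to $H_e$.
\item If it is fully dependent and $\Lambda_1\subsetneq\Lambda$, then there is a dependent system with space $\Lambda/\Lambda_1$ and rank function $\Lambda_2/\Lambda_1\mapsto v(\Lambda_2)-v(\Lambda_1)$.
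\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose a basis with $m_e(\lambda_1)=1$ and $\lambda_2,\ldots,\lambda_r\in\ker m_e$. At a general point of $H_e$, the form $\ell_e\,\omega_{\lambda_1}\wedge\cdots\wedge\omega_{\lambda_r}$ is regular and equals $u_e\wedge\omega_{\lambda_2}\wedge\cdots\wedge\omega_{\lambda_r}$. Its vanishing means that $\omega_{\lambda_2}\wedge\cdots\wedge\omega_{\lambda_r}$ pulls back to zero on $H_e$.

For (2), put $V_1=V(\Lambda_1)$ and choose a relation $\tau\notin\Lambda_1\otimes K$. Let $x\in X$ be general, so that $\tau$ is regular at $x$ and $\tau(x)\notin\Lambda_1$. Consider the affine subspace $X'=x+V_1^\perp$. If $u_f\in V_1$, then $\ell_f$ is a nonzero constant on $X'$. For all other $f$, the functional $m_f$ vanishes on $\Lambda_1$, and $H_f\cap X'$ is a hyperplane of $X'$.

These hyperplanes are distinct. Indeed, a coincidence requires $u_f-cu_g\in V_1$ and $\ell_f(x)=c\ell_g(x)$. The first condition determines $c$, and the second then fails for general $x$. We obtain a system on $X'$ with space $\Lambda/\Lambda_1$, in which the span attached to $\Lambda_2/\Lambda_1$ is $V(\Lambda_2)/V_1$. The restriction of $\tau$ gives a nonzero relation.
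\end{proof}

Given an identity \eqref{eq:identity} that is simple, let the $H_f$ be the distinct hyperplanes $\{\ell_{ij}=0\}$, and put
\begin{equation}\label{eq:system}
\Lambda=\Big\{\lambda\in\C^k:\sum_i\lambda_i=0\Big\},\qquad
m_f(\lambda)=\sum_i\lambda_i\operatorname{ord}_{H_f}T_i.
\end{equation}
Then $\omega_\lambda=\sum_i\lambda_i\,dT_i/T_i$.

\begin{lemma}\label{lem:translate}
For a simple minimal identity, the system \eqref{eq:system} is fully dependent, and $v(\Lambda)$ is the rank of the identity.
\end{lemma}

\begin{proof}
Each $\ell_f$ divides some terms but not all, so $m_f\ne0$. This gives the assertion on the rank.

If $\sum_ib_iT_i=0$ with constants $b_i$, then differentiation shows that $(b_iT_i)_i$ is a relation. Suppose that $a\in\C^k$ is orthogonal to all relations. Then $\sum_ib_iT_i=0$ implies $\sum_ia_ib_iT_i=0$. Starting from \eqref{eq:identity}, we get $\sum_ia_i^tT_i=0$ for all integers $t\ge0$. Hence the terms with any given value of $a_i$ sum to zero. By minimality $a$ is constant, so it vanishes on $\Lambda$.
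\end{proof}

The next two lemmas use the symmetric tensor
\[
Q(\lambda)=\sum_{f\in\A}m_f(\lambda)\frac{u_f\otimes u_f}{\ell_f^2}.
\]
For constant $\lambda$, it is the negative of the Hessian of $\sum_fm_f(\lambda)\log\ell_f$.

\begin{lemma}\label{lem:hessian}
A fully dependent system satisfies $2v(\Lambda)\le|\A|+\dim\Lambda$.
\end{lemma}

\begin{proof}
The relations form a vector space over the infinite field $K$, and no $m_f$ vanishes on it. Choose a relation $\tau=\sum_i\tau_i\lambda_i$ with $m_f(\tau)\ne0$ for every $f$. Differentiating $\sum_i\tau_i\omega_{\lambda_i}=0$ gives $Q(\tau)=\sum_id\tau_i\otimes\omega_{\lambda_i}$, so $\rank Q(\tau)\le\dim\Lambda$. On the other hand, $Q(\tau)=U^\top\Delta U$, where $U$ has rank $v(\Lambda)$ and $\Delta$ is an invertible diagonal matrix of size $|\A|$. Sylvester's inequality gives $\rank Q(\tau)\ge2v(\Lambda)-|\A|$.
\end{proof}

The following lemma is the one-dimensional case of Lemma~\ref{lem:jump}, with a better constant. Its last step is the argument of \cite[Lemma~2.2]{HT}.

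\begin{lemma}[No rank-jump lemma for one form]\label{lem:one}
If $\dim\Lambda=1$ and $N=v(\Lambda)\ge1$, then $v_e(\Lambda)\ge N-2$ for some $e\in\A$.
\end{lemma}

\begin{proof}
We may assume that $\dim X=N$. Fix $\lambda\ne0$, and write $a_f=m_f(\lambda)$ and $Q=Q(\lambda)$.

Suppose that $\det Q=0$ identically. Where a gradient map has constant rank, its fibres are locally affine subspaces \cite{HN}. Hence, through a general point $x$, there is a line $x+tz$ along which $\sum_fa_fu_f/\ell_f$ is constant. The line meets some $H_f$, say at $t=t_0$. Let $S$ index the hyperplanes containing $x+t_0z$. For $f\in S$ we have $\ell_f(x+tz)=(1-t/t_0)\ell_f(x)$, so the absence of a pole at $t_0$ gives $\sum_{f\in S}a_fu_f/\ell_f(x)=0$. For general $x$, no nonempty $S$ satisfies this equation. Thus $\det Q\ne0$.

Since $\det Q$ tends to zero at infinity on a general line, it has a pole along some $H_e$. Take $\ell_e$ as the first coordinate, and multiply the first row and column of $Q$ by $\ell_e$. The resulting matrix $\widetilde Q$ is regular at a general point of $H_e$. There it is block diagonal, with blocks $a_e$ and the matrix $Q$ of the restricted system. Its corank on $H_e$ is therefore at least $\gamma=N-1-v_e(\Lambda)$. Every derivative of $\det\widetilde Q$ of order less than $\gamma$ is a combination of minors of size greater than $N-\gamma$, and so vanishes on $H_e$. Thus $\ell_e^2\det Q$ vanishes to order at least $\gamma$ along $H_e$. The pole forces $\gamma\le1$.
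\end{proof}

\section{Weights on vector configurations}

In this section a system is fixed, $N=v(\Lambda)\ge1$, $r=\dim\Lambda$, and $\delta=1/100$. The system is \emph{balanced} if
\[
v(\Lambda')\ge\frac Nr\dim\Lambda'\qquad\text{for every subspace }\Lambda'\subseteq\Lambda.
\]
A function $w:\A\to[0,\infty)$ is \emph{admissible} if $w(\{f:u_f\in U\})\le\dim U$ for every subspace $U\subseteq V$.

\subsection{Polymatroid intersection}

For a nondecreasing submodular function $\rho$ on the subsets of $\A$ with $\rho(\emptyset)=0$, let $P(\rho)$ be the set of $w\ge0$ with $w(S)\le\rho(S)$ for all $S\subseteq\A$.

\begin{theorem}[Edmonds \cite{Ed}]\label{thm:edmonds}
For two such functions $\rho_1,\rho_2$,
\[
\max\{w(\A):w\in P(\rho_1)\cap P(\rho_2)\}=\min_{S\subseteq\A}\big(\rho_1(S)+\rho_2(\A\setminus S)\big).
\]
If $\rho$ is the rank function of a matroid, then $P(\rho)$ is the convex hull of the indicator vectors of the independent sets.
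\end{theorem}

In particular, every admissible $w$ is dominated by an admissible function of total weight $N$, and the latter is a convex combination of indicator vectors of bases of $V$. Fix a Hermitian inner product on $V$. Hadamard's inequality, applied to each basis, gives
\begin{equation}\label{eq:hadamard}
\inf_{A\in\SL(V)}\sum_fw_f\log|Au_f|>-\infty\qquad(w\text{ admissible},\ w(\A)=N).
\end{equation}

\subsection{Isotropic position}

Let $\Pi_y$ denote the orthogonal projection onto the line spanned by $y$. The next lemma is a variant of the scalings in \cite{Le,Ba,Fo}.

\begin{lemma}\label{lem:scaling}
Let $\varepsilon>0$.
\begin{enumerate}
\item If the system is balanced, there are Hermitian inner products on $V$ and $\Lambda^*$ and a constant $t>0$ such that the weights $w_f=t|u_f|^\varepsilon|m_f|$ satisfy
\[
\sum_fw_f\Pi_{u_f}\le\Big(1+\frac\delta N\Big)I,\qquad
\sum_fw_f\frac{|Pm_f|^2}{|m_f|^2}\ge\frac Nr\rank P-\delta
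\]
for every orthogonal projection $P$ on $\Lambda^*$.
\item If $w$ is admissible and $w(\A)=N$, there are a Hermitian inner product on $V$ and a constant $t>0$ such that the weights $p_f=t|u_f|^\varepsilon$ satisfy
\[
p(\A)=N,\qquad \sum_f(w_f+p_f)\Pi_{u_f}\le(2+\delta)I.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Start with arbitrary inner products. Let $\|A\|$ be the Hilbert--Schmidt norm, and put $D_A=AA^*/\|A\|^2$. This matrix is positive semidefinite and has trace one. For Hermitian $Y$, the derivatives at $s=0$ of $\log|e^{sY}Ay|$ and $\log\|e^{sY}A\|$ are $\tr(Y\Pi_{Ay})$ and $\tr(YD_A)$. We also use that a Hermitian matrix orthogonal to all traceless Hermitian matrices is scalar.

For (1), put $\rho_1(S)=\rank\{u_f:f\in S\}$ and $\rho_2(S)=(N/r)\rank\{m_f:f\in S\}$. Given $S$, let $\Lambda'$ be the common kernel of the $m_f$ with $f\notin S$. Then
\[
\rho_1(S)\ge v(\Lambda')\ge\frac Nr\dim\Lambda'=N-\rho_2(\A\setminus S).
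\]
By Theorem~\ref{thm:edmonds}, there is $w^0\in P(\rho_1)\cap P(\rho_2)$ of total weight $N$. For $A\in\SL(V)$ and $B\in\SL(\Lambda^*)$, we have
\[
\Phi(A,B):=N\log\sum_f|Au_f|^\varepsilon|Bm_f|\ge\sum_fw^0_f\big(\varepsilon\log|Au_f|+\log|Bm_f|\big).
\]
The right side is bounded below, by \eqref{eq:hadamard} for $w^0$ in $V$ and for $(r/N)w^0$ in $\Lambda^*$. Hence $\Phi+\delta\varepsilon\log\|A\|+\delta\log\|B\|$ attains a minimum. At the minimum, let $w_f$ be proportional to $|Au_f|^\varepsilon|Bm_f|$, with total weight $N$. The vanishing of the derivatives gives
\[
\sum_fw_f\Pi_{Au_f}+\delta D_A=\frac{N+\delta}{N}I,\qquad
\sum_fw_f\Pi_{Bm_f}+\delta D_B=\frac{N+\delta}{r}I,
\]
where the scalars are found by taking traces. Pulling back the inner products by $A$ and $B$ proves (1).

For (2), minimize
\[
\sum_fw_f\log|Au_f|+\frac N\varepsilon\log\sum_f|Au_f|^\varepsilon+\delta\log\|A\|
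\]
over $\SL(V)$. The first two terms are bounded below by \eqref{eq:hadamard}, so the minimum exists. With $p_f$ proportional to $|Au_f|^\varepsilon$ and $p(\A)=N$, we obtain
\[
\sum_f(w_f+p_f)\Pi_{Au_f}+\delta D_A=\frac{2N+\delta}{N}I.\qedhere
\]
\end{proof}

\section{Ranks of vanishing sums}

\subsection{The rank bound}

Our main bound does not involve the degree or the number of variables.

\begin{theorem}\label{thm:main}
Let $\F$ be a field of characteristic zero and let $k\ge2$. Every simple minimal identity \eqref{eq:identity} over $\F$ has rank at most
\[
80(k-1)h_{k-2}\le80k(1+\log k).
\]
\end{theorem}

By Lemma~\ref{lem:translate}, this is a special case of the next theorem, which is proved in Subsection~\ref{subsec:proof}.

\begin{theorem}\label{thm:general}
Every fully dependent system with $\dim\Lambda=r$ satisfies
\[
v(\Lambda)\le80\,r\,h_{r-1}.
\]
\end{theorem}

Theorem~\ref{thm:general} also gives a criterion for algebraic independence. Let $P_1,\ldots,P_r$ be products of integer powers of linear forms, and consider the system with $\omega_\lambda=\sum_i\lambda_i\,dP_i/P_i$ for $\lambda\in\C^r$. If $v(\Lambda')>80\,a\,h_{a-1}$ for every subspace $\Lambda'$ of every dimension $a\ge1$, then the system contains no circuit. The $P_i$ are then algebraically independent, by the Jacobian criterion.

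\subsection{Product decompositions and linear subspaces}

The \emph{product rank} of a homogeneous polynomial is the least number of products of linear forms whose sum it is. For two products $T,T'$, let $\Delta(T,T')$ be the dimension of the span of the linear factors of $TT'/\gcd(T,T')^2$. Rank bounds give uniqueness statements by a standard argument; compare \cite{KSh}.

\begin{corollary}\label{cor:unique}
Let $T_1,\ldots,T_k$ be nonzero products of $d$ linear forms over $\F$, with $\Delta(T_i,T_j)>80(2k-1)h_{2k-2}$ for $i\ne j$. Then $T_1+\cdots+T_k$ has product rank $k$, and its decomposition into $k$ products is unique up to order.
\end{corollary}

\begin{proof}
Suppose that $\sum_iT_i=\sum_jT'_j$, with at most $k$ nonzero products on the right. Split the difference into minimal identities. If one of them contained $T_i$ and $T_j$ with $i\ne j$, then removing its common factor would leave a simple minimal identity of rank at least $\Delta(T_i,T_j)$ with at most $2k$ terms. This contradicts Theorem~\ref{thm:main}. Thus the $T_i$ lie in $k$ different identities. Each of these contains some $T'_j$, and hence exactly one.
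\end{proof}

The following theorem is the content of the two conjectures in \cite{IS}. The bounds in part (1) are shown there to be best possible.

\begin{theorem}\label{thm:split}
Let $\F$ be a field of characteristic zero, let $k\ge2$ and $d\ge3$, and let $Z$ be a projective $s$-plane contained in the hypersurface
\[
\sum_{i=1}^k\prod_{j=1}^dx_{ij}=0\qquad\text{in }\mathbb P^{kd-1}.
\]
\begin{enumerate}
\item If $k$ is even and $s\ge kd/2$, or if $k$ is odd and $s\ge(k-1)d/2+1$, then one of the $k$ products vanishes on $Z$.
\item If $k$ is even and $s\ge kd/2-1$, then one of the products, or the sum of two of them, vanishes on $Z$.
\end{enumerate}
\end{theorem}

The proof is given in Subsection~\ref{subsec:split}.

\subsection{Examples}

\begin{example}\label{ex:linear}
The rank can grow linearly in $k$. For $k\ge3$, taking finite differences gives
\[
\sum_{t=0}^{k-1}(-1)^t\binom{k-1}{t}\prod_{j=1}^{k-2}(x_j+ty_j)=0.
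\]
This identity is simple and has rank $2k-4$. It is minimal, because any $k-1$ of the binary forms $(x+ty)^{k-2}$ are linearly independent.
\end{example}

\begin{example}
The hypothesis on the characteristic cannot be dropped; compare \cite{KSx}. Let $U$ be the $\F_2$-span of $x_1,\ldots,x_n$, and put $P(z)=\prod_{u\in U}(z+u)$. Since $P$ is additive in $z$, we have $P(y)+P(z)+P(y+z)=0$. This is a simple minimal identity with three terms and rank $n+2$.
\end{example}

\begin{example}
The hyperplane in Lemma~\ref{lem:one} cannot be chosen arbitrarily. The form
\[
d\log z+\sum_{j=1}^nd\log\frac{y_j+z}{y_j}
\]
has $v=n+1$. Its restriction to $z=0$ has $v_e=0$, whereas its restriction to $y_1=0$ has $v_e=n$.
\end{example}

\subsection{Auxiliary lemmas}

Fix a system with $N=v(\Lambda)\ge1$, and keep $\delta=1/100$. If $e,f,g$ are distinct members of a pencil, then $u_e=au_f+bu_g$ for some scalars $a,b$. Let $\kappa\ge1$ bound the absolute values of all such coefficients, and fix $\varepsilon>0$ with
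\begin{equation}\label{eq:epsilon}
(2\kappa)^\varepsilon\le1+\delta.
\end{equation}
These choices do not depend on an inner product. When an inner product is given, we write
\[
c(f,g)=\frac{|\langle u_f,u_g\rangle|^2}{|u_f|^2|u_g|^2}=\tr(\Pi_{u_f}\Pi_{u_g}).
\]

For weights $w\ge0$ and a finite set $S$, let $w^\circ(S)=w(S)-\max_{f\in S}w_f$, with $w^\circ(\emptyset)=0$. For $e\in\A$, put
\[
R_w(e)=\sum_{L\ni e}w^\circ(L\setminus\{e\}),
\]
where $L$ runs over pencils. This measures the weight that collides under restriction to $H_e$. It is nondecreasing and positively homogeneous in $w$.

\begin{lemma}\label{lem:collision}
If $w$ is admissible, then $R_w(e)\le36$ for some $e\in\A$.
\end{lemma}

\begin{proof}
By monotonicity, we may assume that $w(\A)=N$. Take the inner product and the weights $p$ from Lemma~\ref{lem:scaling}\,(2), and put $W=w+p$. Then
\begin{equation}\label{eq:frame}
\sum_fW_f\,c(e,f)\le2+\delta\qquad(e\in\A).
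\end{equation}
For distinct members $e,f,g$ of a pencil, $|u_e|\le2\kappa\max\{|u_f|,|u_g|\}$. Hence \eqref{eq:epsilon} gives
\begin{equation}\label{eq:partner}
p_e\le(1+\delta)\max\{p_f,p_g\}.
\end{equation}
For a pencil $L$, define
\[
G_L=\sum_{f,g\in L,\ f\ne g}W_fW_g\,c(f,g),
\]
the sum being over ordered pairs. By \eqref{eq:frame}, $\sum_LG_L\le2(2+\delta)N$.

A positive semidefinite operator $M$ on a plane satisfies $\tr M^2\ge(\tr M)^2/2$. Applied to $\sum_{f\in L}q_f\Pi_{u_f}$, this gives
\begin{equation}\label{eq:plane}
\sum_{f,g\in L}q_fq_g\,c(f,g)\ge\tfrac12q(L)^2\qquad(q\ge0).
\end{equation}
In particular, $c(e,f)+c(e,g)+c(f,g)\ge3/4$ for distinct $e,f,g\in L$.

For $e\in L$, let $F=\{f\in L:c(e,f)<1/4\}$ and $D_L(e)=w^\circ(F)$. Any two distinct members $f,g$ of $F$ have $c(f,g)>1/4$. By \eqref{eq:frame}, the indices $f$ with $c(e,f)\ge1/4$ have total $w$-weight at most $4(2+\delta)$. Therefore
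\begin{equation}\label{eq:R}
R_w(e)\le4(2+\delta)+\sum_{L\ni e}D_L(e).
\end{equation}

We claim that $\sum_{e\in L}p_eD_L(e)\le6.9\,G_L$. If $|F|\le1$ then $D_L(e)=0$, so we may assume that $|L|\ge3$. We use three estimates. First,
\[
D_L(e)^2\le w(F)\,w^\circ(F)\le\sum_{f,g\in F,\ f\ne g}w_fw_g\le4G_L.
\]
Second, if $|F|\ge2$, then \eqref{eq:partner} gives $g\in F$ with $p_e\le(1+\delta)p_g$. Since $4G_L\ge2p_g\,w(F\setminus\{g\})\ge2p_gD_L(e)$, we get
\[
p_eD_L(e)\le2(1+\delta)G_L.
\]
Third, let $p'$ be the total $p$-weight of $L$ after its two heaviest members are removed, and let $t$ be the third largest value of $p$ on $L$. Put $q_f=\min\{p_f,t\}$, so that $q(L)=p'+2t$. Subtracting the diagonal terms from \eqref{eq:plane} gives
\[
G_L\ge\tfrac12q(L)^2-t\,q(L)\ge\tfrac12(p')^2.
\]
Apply the second estimate to the two heaviest members, and the first and third to the others. The result is
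\[
\sum_{e\in L}p_eD_L(e)\le4(1+\delta)G_L+2\sqrt2\,G_L\le6.9\,G_L,
\]
as claimed. It now follows from \eqref{eq:R} that
\[
\sum_ep_eR_w(e)\le8.04N+6.9\cdot4.02N<36N.
\]
Since $p(\A)=N$, the lemma follows.
\end{proof}

\begin{lemma}[No rank-jump lemma]\label{lem:jump}
Let a balanced system be given, with $N=v(\Lambda)\ge1$ and $r=\dim\Lambda$. There is $e\in\A$ such that
\[
v_e(\Lambda')\ge\frac Nr\dim\Lambda'-80\qquad\text{for every subspace }\Lambda'\subseteq\Lambda.
\]
\end{lemma}

\begin{proof}
Take the inner products and weights from Lemma~\ref{lem:scaling}\,(1), and write $w_f=\alpha_f|m_f|$ with $\alpha_f=t|u_f|^\varepsilon$. For every subspace $U\subseteq V$, the first inequality there gives
\begin{equation}\label{eq:flat}
w(\{f:u_f\in U\})\le\Big(1+\frac\delta N\Big)\dim U.
\end{equation}
Thus $w/(1+\delta)$ is admissible. By Lemma~\ref{lem:collision}, we can choose $e$ with $R_w(e)\le36(1+\delta)$.

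Let $\Lambda'$ be a subspace. Let $P$ be the orthogonal projection on $\Lambda^*$ whose kernel is the annihilator of $\Lambda'$, and put $\theta_f=|Pm_f|/|m_f|\le1$. Then
\begin{equation}\label{eq:lower}
\sum_fw_f\theta_f^2\ge\frac Nr\dim\Lambda'-\delta.
\end{equation}
The span attached to $\Lambda'$ in the restriction to $H_e$ is a subspace of $V/\C u_e$. Let $U$ be its preimage in $V$, so that $\dim U=v_e(\Lambda')+1$. If $u_f\notin U$, then $f$ lies in a pencil $L\ni e$, and by the definition of $U$ this pencil satisfies
\begin{equation}\label{eq:cancel}
\sum_{g\in L\setminus\{e\}}Pm_g=0.
\end{equation}

We bound the sum in \eqref{eq:lower} from above. By \eqref{eq:flat}, the indices with $u_f\in U$ contribute at most $\dim U+\delta$. Those with $c(e,f)\ge1/2$ contribute at most $2(1+\delta)$, by the first inequality of Lemma~\ref{lem:scaling}\,(1).

Every remaining index lies in a pencil $L\ni e$ satisfying \eqref{eq:cancel}. In such a pencil, let $f$ be a member of $L\setminus\{e\}$ of largest weight. The other members of $L\setminus\{e\}$ contribute at most $w^\circ(L\setminus\{e\})$. If $f$ has not yet been counted, then $c(e,f)<1/2$. For $g\in L\setminus\{e,f\}$, write $u_f=au_e+bu_g$. Then
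\[
|u_f|\le\sqrt2\operatorname{dist}(u_f,\C u_e)\le\sqrt2\,\kappa|u_g|,
\]
and so $\alpha_f\le(1+\delta)\alpha_g$ by \eqref{eq:epsilon}. With \eqref{eq:cancel}, this gives
\[
w_f\theta_f^2\le\alpha_f|Pm_f|\le\sum_{g\in L\setminus\{e,f\}}\alpha_f|m_g|\le(1+\delta)\,w^\circ(L\setminus\{e\}).
\]
Adding the contributions, we obtain
\[
\frac Nr\dim\Lambda'-\delta\le v_e(\Lambda')+1+\delta+2(1+\delta)+(2+\delta)R_w(e).
\]
Since $(2+\delta)R_w(e)<74$, the conclusion follows.
\end{proof}

\begin{lemma}\label{lem:degree}
Consider an identity \eqref{eq:identity} with $d\ge2$.
\begin{enumerate}
\item Its rank is at most $kd/2$.
\item If it is minimal and $k\ge3$, its rank is at most $(k-1)d/2+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the rank. The map $x\mapsto(\ell_{ij}(x))$ has an $N$-dimensional image in $\C^{kd}$, on which $\sum_ic_i\prod_jx_{ij}$ vanishes. The image contains a point with no zero coordinate. The Hessian of this polynomial at that point is block diagonal. Up to nonzero scalings of rows and columns, each block is the $d\times d$ matrix with zeros on the diagonal and ones elsewhere, whose eigenvalues are $d-1$ and $-1$. The Hessian is therefore nondegenerate. The image is totally isotropic for it, which proves (1).

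For (2), assume first that the identity is simple. Suppose that some linear form divides exactly one term, say $T_k$. The factors of $T_1,\ldots,T_{k-1}$ span a space of dimension $N$, because $T_k$ is a polynomial in them. On the hyperplane defined by this form we obtain an identity with $k-1$ nonzero terms and rank $N-1$, and (1) gives the result. Otherwise each linear factor divides at least two terms, so the system \eqref{eq:system} has $|\A|\le kd/2$. Lemmas~\ref{lem:translate} and~\ref{lem:hessian} give
\[
N\le\frac{kd}4+\frac{k-1}2\le\frac{(k-1)d}2+1,
\]
where the last inequality is equivalent to $2k-6\le(k-2)d$.

In general, let the greatest common divisor of the terms have degree $d-d'$. If $d'\ge2$, then $N\le d-d'+(k-1)d'/2+1$ by the simple case. If $d'=1$, then $N\le(d-1)+(k-1)$. If $d'=0$, then $N\le d$. Each of these bounds is at most $(k-1)d/2+1$, since $k\ge3$ and $d\ge2$.
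\end{proof}

\subsection{Proof of the rank bound}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $g(r)=80h_{r-1}$. Let $C(r)$ be the statement that every circuit of dimension $a\le r$ has rank function satisfying $v(\Lambda)\le a\,g(a)$. We first show that $C(r)$ controls quotients, and then prove it by induction.

\medskip\noindent\emph{Step 1: quotients.}
Assume $C(j)$. We claim that if $\Lambda$ is fully dependent and $\Lambda_1$ has codimension $j$, then
\begin{equation}\label{eq:quotient}
v(\Lambda)-v(\Lambda_1)\le j\,g(j).
\end{equation}
By Lemma~\ref{lem:inherit}\,(2), there is a dependent system with space $\Lambda/\Lambda_1$. It contains a circuit $\Lambda_2/\Lambda_1$, of some dimension $a$ with $1\le a\le j$. By $C(j)$,
\[
v(\Lambda_2)-v(\Lambda_1)\le a\,g(a)\le a\,g(j).
\]
Repeat this with $\Lambda_2$ in place of $\Lambda_1$ until $\Lambda$ is reached. The sum of the inequalities is \eqref{eq:quotient}.

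\medskip\noindent\emph{Step 2: circuits.}
In a circuit of dimension one, $\omega_\lambda=0$. There are then no hyperplanes, so $C(1)$ holds.

Let $r\ge2$, assume $C(r-1)$, and suppose that a circuit $\Lambda$ of dimension $r$ has $N=v(\Lambda)>r\,g(r)$. For a nonzero subspace $\Lambda_1$ of codimension $j\ge1$, Step~1 gives
\[
v(\Lambda_1)\ge N-j\,g(j)\ge N-j\frac Nr=\frac Nr\dim\Lambda_1.
\]
Thus the system is balanced. Choose $e$ as in Lemma~\ref{lem:jump}. By Lemma~\ref{lem:inherit}\,(1), the subspace $\ker m_e$ is dependent in the restriction to $H_e$. It therefore contains a circuit $\Lambda'$ of that restriction, of dimension $a$ with $1\le a\le r-1$. Lemma~\ref{lem:jump} and $C(r-1)$ give
\[
\frac Nr\,a-80\le v_e(\Lambda')\le a\,g(a).
\]
Hence
\[
\frac Nr\le g(a)+\frac{80}a=g(a+1)\le g(r),
\]
a contradiction. This proves $C(r)$ for all $r$.

\medskip\noindent\emph{Step 3: the general case.}
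For any fully dependent system of dimension $r$, apply \eqref{eq:quotient} with $\Lambda_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} to the system \eqref{eq:system}, which has dimension $k-1$, and use Lemma~\ref{lem:translate}.
\end{proof}

\subsection{Proof of the splitting conjectures}\label{subsec:split}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Assume that none of the $k$ products vanishes on $Z$. Their restrictions form an identity \eqref{eq:identity} of rank $s+1$. Split it into minimal identities with $k_1,k_2,\ldots$ terms, where each $k_a\ge2$. By Lemma~\ref{lem:degree}, the rank of the $a$th identity is at most $k_ad/2$, and at most $k_ad/2-(d/2-1)$ if $k_a\ge3$. Let $t$ be the number of indices $a$ with $k_a\ge3$. Then
\[
s+1\le\frac{kd}2-t\Big(\frac d2-1\Big).
\]
If $k$ is odd, then $t\ge1$, and so $s\le(k-1)d/2$. If $k$ is even, then $s\le kd/2-1$. This proves (1). Since $d\ge3$, the equality $s=kd/2-1$ forces $t=0$. The products then cancel in pairs on $Z$, which proves (2).
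\end{proof}

\end{document}
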